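\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb R}
\newcommand\I{\mathbb I}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\eps{\varepsilon}
\newcommand\sA{\mathsf A}
\newcommand\sC{\mathsf C}
\newcommand\sD{\mathsf D}
\newcommand\sF{\mathsf F}
\newcommand\sO{\mathsf O}
\newcommand\sS{\mathsf S}
\newcommand\sU{\mathsf U}
\newcommand\sW{\mathsf W}

\begin{document}
\title{A sharp threshold for random greedy edge colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random greedy algorithm for online edge colouring. The edges of an $n$-vertex graph of maximum degree $\Delta$ arrive in an order fixed in advance, and each receives a uniformly random legal colour out of $q$. Bar-Noy, Motwani and Naor proposed in 1992 that $q=(1+o(1))\Delta$ should suffice when $\Delta$ is much larger than $\log n$. We show that this is false, and that the correct constant is
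$$\gamma_*=\big(1-e^{-4\pi/(3\sqrt3)}\big)^{-1}=1.0977\ldots.$$
With $\gamma\Delta$ colours and $\gamma>\gamma_*$, the algorithm succeeds with high probability on every graph and in every order, provided $\Delta$ exceeds a fixed power of $\log n$. For $\gamma<\gamma_*$, it fails with high probability on a bipartite graph with $\Delta^{O(\log\Delta)}$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

We study the simplest randomised algorithm for colouring the edges of a graph online. It goes back to~\cite{BMN}, and was analysed in special cases in~\cite{DGS}. One of our tools, a coupling argument for concentration, comes from the work of Brightwell and Luczak~\cite{BL} and Luczak~\cite{L} on routing in networks, and our aim is to find how many colours the algorithm needs on a worst-case input.

Let $G$ be a simple graph on $n$ vertices with maximum degree at most $\Delta$. Its edges are numbered $1,2,\dots$ in an order fixed in advance. The \emph{palette} $A_v(t)$ of a vertex $v$ is the set of colours in $[q]=\{1,\dots,q\}$ not used at $v$ by the first $t$ edges. When $e=uv$ arrives, the \emph{random greedy algorithm} gives it a colour chosen uniformly from $A_u(e-1)\cap A_v(e-1)$. If this set is empty, the algorithm \emph{fails}. Equivalently, a call between $u$ and $v$ is routed through one of $q$ intermediate nodes, along a random free path of two links of unit capacity.

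Until a failure, the size $r_v(t)$ of $A_v(t)$ is deterministic. If distinct palettes were independent, we would have
\begin{equation}\label{eq.indep}
|A_u(t)\cap A_v(t)|\approx r_u(t)r_v(t)/q,
\end{equation}
and $(1+\eps)\Delta$ colours would be enough.

Bar-Noy, Motwani and Naor~\cite{BMN} showed that no online algorithm beats the trivial bound $2\Delta-1$ when $\Delta$ is very small compared with $n$. They conjectured that $(1+o(1))\Delta$ colours suffice when $\Delta/\log n\to\infty$, and put forward the random greedy algorithm as a candidate. The existence of \emph{some} such algorithm is now known. Kulkarni, Liu, Sah, Sawhney and Tarnawski~\cite{KLSST} reached the ratio $e/(e-1)$, and Blikstad, Svensson, Vintan and Wajc reached $1+o(1)$, first with a randomised algorithm~\cite{BSVW1} and then with a deterministic one~\cite{BSVW2}. These algorithms differ from the original candidate.

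For the random greedy algorithm itself, \eqref{eq.indep} is easy for the edges of a tree. Dudeja, Goswami and Saks~\cite{DGS} proved that $(1+\eps)\Delta$ colours suffice if the order is uniformly random, or if $n=O(\Delta)$. They left open the case of a general graph in a general order. We know of no earlier bound below $(2-o(1))\Delta$ in that case, nor of a counterexample.

In this paper we find the exact ratio. Set
$$
T_*=\int_0^\infty\frac{dx}{1-x+x^2}=\frac{4\pi}{3\sqrt3},\qquad \gamma_*=\frac1{1-e^{-T_*}}=1.0977\ldots.
$$

\begin{theorem}\label{thm.main}
There is an absolute constant $c_0>0$ such that the following hold for each fixed $\gamma>1$ and all sufficiently large $\Delta$.
\begin{enumerate}
\item Suppose $\gamma>\gamma_*$, $q\ge\gamma\Delta$ and $\log n\le\Delta^{c_0}$. For every graph $G$ and every order, the algorithm colours all the edges with probability at least $1-\exp(-\Delta^{c_0})$.
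\item Under the same assumptions and with the same probability, the two sides of \eqref{eq.indep} agree to within a factor $1+O(q^{-1/10})$, for all $t$ and all distinct $u,v$.
\item Suppose $\gamma<\gamma_*$ and $q\le\gamma\Delta$. There is a bipartite graph with maximum degree at most $\Delta$ and $\log n=O(\log^2\Delta)$, and an order of its edges, for which the algorithm fails with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Part~(1) does not cover degrees between $\log n$ and $(\log n)^{1/c_0}$, nor an adversary who sees the colours before choosing the next edge. We say nothing about $\gamma=\gamma_*$.

Our argument resembles that of~\cite{BL,L}, which has three steps. One shows that discrepancies contract in a distance tailored to the process, as long as it stays in a set of good states. This yields concentration of measure that does not deteriorate with time. Concentration then makes products such as \eqref{eq.indep} factorise.

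For part~(1), our distance is a weighted sum of squares, and $T_*$ is the lifetime of the differential equation that defines the weight. Unlike~\cite{BL}, we pass from contraction to concentration through a spectral gap, that of a Markov chain which exchanges two colours on Kempe components. For part~(3), we use a coupling in the manner of~\cite{BL,L}. The factorised equations then turn out to be unstable, and amplify the algorithm's own noise.

Some other ingredients are also borrowed. Martingales like those of Section~\ref{S:large} appear in~\cite{BSVW1,DGS}. The growth of a bias along a tree, which is our last step, is the mechanism behind the ratio $e/(e-1)$ in~\cite{KLSST}; see also~\cite{BSVW2}. Lemma~\ref{lem.ising} uses the Bochner method of~\cite{BCDP}.

Section~\ref{S:prelim} collects concentration inequalities and defines the coupling. Sections~\ref{S:contract} and~\ref{S:amplify} treat the linearised equations for $\gamma>\gamma_*$ and $\gamma<\gamma_*$ respectively. We prove parts~(1) and~(2) of Theorem~\ref{thm.main} in Section~\ref{S:large}, and part~(3) in Section~\ref{S:small}.

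\section{Preliminaries}\label{S:prelim}

Asymptotic notation refers to $q\to\infty$. The letters $c,C$ denote positive constants that may change from line to line and may depend on $\gamma$. We write $\|\cdot\|$ for the Euclidean and operator norms.

We use Freedman's inequality in the matrix form due to Tropp~\cite{T}.

\begin{theorem}\label{thm.freedman}
Let $(X_t)$ be a martingale of real symmetric $d\times d$ matrices, with $X_0=0$ and increments of norm at most $R$. Let $V_t=\sum_{s\le t}\E[(X_s-X_{s-1})^2\mid\mathcal F_{s-1}]$. Then, for $x,V>0$,
$$
\P\big(\|X_t\|\ge x\text{ and }\|V_t\|\le V\text{ for some }t\big)\le2d\exp\Big(-\frac{x^2}{2V+2Rx/3}\Big).
$$
\end{theorem}

We also use the martingale central limit theorem~\cite[Section~3.2]{HH}. If the increments in a sequence of real martingales started at $0$ are uniformly $o(1)$, and the sums of their conditional variances tend to $1$ in probability, then the final values tend in law to a standard normal.

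For $B\subseteq[q]$, let $K_B$ be the following Markov kernel on subsets $A$ of $[q]$. It deletes from $A$ a uniformly random element of $A\cap B$, or of $A$ if $A\cap B=\emptyset$, and it fixes the empty set. Call a random set, or its law, \emph{sequential} if it is obtained from $[q]$ by finitely many independent steps of this form: at step $s$, with probability $p_s$, we draw $B$ from a prescribed law and apply $K_B$, and otherwise we do nothing. We require $\sum_sp_s\le q$. A quantity is \emph{negligible} if it is $O(\exp(-q^{1/10}))$.

\begin{lemma}\label{lem.coupling}
Let $A$ be sequential, and let $F$ be $1$-Lipschitz for the distance $|A\triangle A'|$. Then $|F(A)-\E F(A)|\le q^{3/5}$, except with probability at most $2\exp(-q^{1/5}/3)$. If $A$ and $B$ are independent and sequential, then $|A\cap B|$ is within $2q^{3/5}$ of its mean, except with negligible probability.
\end{lemma}

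\begin{proof}
Realise $K_B$ by listing $B$ in random order, then its complement in random order, and deleting the first listed element of $A$. Couple two copies by using the same lists and the same idle steps. Two sets at distance $1$ remain at distance at most $1$, so by the triangle inequality the distance never increases.

The conditional expectation of $F$ is therefore a $1$-Lipschitz function of the current set. The Doob martingale has increments at most $2$, and conditional variance at most $p_s$ at step $s$. Theorem~\ref{thm.freedman} gives the first claim. For the second, apply the first to $|A\cap B|$ with $A$ fixed, and then to $\sum_{c\in A}\P(c\in B)$.
\end{proof}

The next lemma concerns Ising models with weak individual interactions. In contrast with the spectral conditions in~\cite{BB,EKZ}, it places no restriction on the negative eigenvalues. We claim no novelty for the method of proof.

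\begin{lemma}\label{lem.ising}
For each $\eps\in(0,1)$ there is $\vartheta>0$ with the following property. Let $J$ be a symmetric matrix with zero diagonal, largest eigenvalue at most $1-\eps$, and $\sum_jJ_{ij}^2\le\vartheta$ for all $i$. Let $x$ be a random vector of signs with law proportional to $\exp(x^TJx/2)$. Then, for every vector $\theta$ and every $t>0$,
$$
\P(|\langle\theta,x\rangle|\ge t)\le2\exp\big(-\eps t^2/4\|\theta\|^2\big).
$$
\end{lemma}

\begin{proof}
Multiply the law by $\exp\langle h,x\rangle$, for an arbitrary vector $h$. Let $m_i$ and $v_i=1-m_i^2$ be the mean and variance of $x_i$ given the other spins. For a function $f$, let $\partial_if$ be half the difference of its values at $x_i=1$ and $x_i=-1$. Put
$$
Q_if=(x_i-m_i)\partial_if,\qquad g_i=v_i\partial_if.
$$
Then $Q_i$ is an orthogonal projection, and $\E(Q_if)^2=\E v_i(\partial_if)^2\ge\E g_i^2$.

Condition on all spins but two, say $x_1,x_2$. Write $j=J_{12}$, and let $h_1,h_2$ be the resulting fields. We have $\partial_1f=a+dx_2$ and $\partial_2f=b+dx_1$ for some numbers $a,b,d$. Also
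$$
x_1-m_1=x_1e^{-x_1(h_1+jx_2)}/\cosh(h_1+jx_2),
$$
and similarly for $x_2$. It follows that
$$
\P(x_1,x_2)(x_1-m_1)(x_2-m_2)=\tfrac k4(x_1x_2-\tanh j)(1+\alpha x_1)(1+\beta x_2),
$$
where $|\alpha|,|\beta|\le|j|$, and the constant $k$ is $(1+O(j))v_1v_2$ for all values of the two spins. Hence
$$
\E[Q_1f\,Q_2f]=k\big[(a\beta+d)(b\alpha+d)-(a+d\beta)(b+d\alpha)\tanh j\big].
$$
This is $k(d^2-jab)$, and $j\E[g_1g_2]$ is $kjab$, in each case up to an error
$$
k\,O\big(j^2(a^2+b^2)+|jd|(|a|+|b|)+|j|d^2\big).
$$
For small $j$ their sum is thus at least $k(d^2/2-Cj^2(a^2+b^2))$. Since $ka^2\le C(\E(Q_1f)^2+kd^2)$, and likewise for $b$, we obtain
$$
\E[Q_1f\,Q_2f]\ge-j\E[g_1g_2]-Cj^2\big(\E(Q_1f)^2+\E(Q_2f)^2\big).
$$
Now remove the conditioning and sum over ordered pairs of spins. With $Q=\sum_iQ_i$, we get $\E(Qf)^2\ge(\eps-C\vartheta)\E[fQf]$.

For small $\vartheta$, the operator $Q$ therefore has spectral gap at least $\eps/2$. So $\operatorname{Var}\langle\theta,x\rangle\le2\|\theta\|^2/\eps$ for every $h$. Taking $h=\lambda\theta$ bounds the second derivative of the logarithmic moment generating function. The mean at $h=0$ vanishes by symmetry, and Markov's inequality completes the proof.
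\end{proof}

\section{Analysis of the linear system -- many colours}\label{S:contract}

Fix an ordered graph with all degrees at most $q/\gamma$. For a vector $y$ indexed by the edges, and an edge $e=uv$, put
$$
r_{v,e}=r_v(e-1),\quad \bar N_e=\frac{r_{u,e}r_{v,e}}q,\quad s_{v,e}=\sum_{f\ni v,\,f<e}y_f,\quad \delta_{v,e}=\frac{s_{v,e}}{r_{v,e}}.
$$

To motivate what follows, suppose that each edge $f$ receives a given colour with probability $(1+y_f)/q$. If palettes factorise, then to first order $y_e=-\delta_{u,e}-\delta_{v,e}$. We seek a distance that contracts under this recursion, whatever the order of the edges.

Let $\sA$ be the adjacency matrix and $\sU$ the vertex--edge incidence matrix. Let $\sD$ be diagonal with entries $1/(q-\deg v)$. Since $\sD^{-1}+\sU\sU^T=qI+\sA$, the Woodbury identity gives
\begin{equation}\label{eq.C}
\sC:=\frac2q\,(I+\sU^T\sD\sU)^{-1}=\frac2q\Big(I+\sum_{\ell\ge1}(-q)^{-\ell}\sU^T\sA^{\ell-1}\sU\Big).
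\end{equation}
Set $\Phi(y)=\sum_{e=uv}s_{u,e}s_{v,e}/\bar N_e$ and $\zeta_e=y_e+\delta_{u,e}+\delta_{v,e}$.

\begin{lemma}\label{lem.contract}
Suppose $\gamma>\gamma_*$. There are $C,\eps>0$, depending only on $\gamma$, such that for large $q$ and all $y$,
$$
\|y\|^2\le C\|\zeta\|^2\qquad\text{and}\qquad-\Phi(y)\le(1-\eps)\,y^T\sC^{-1}y.
$$
\end{lemma}

\begin{proof}
For $\eps_1>0$, let $g$ solve
$$
g+rg'=(1+\eps_1)(1+g^2),\qquad g\big((1-1/\gamma)q\big)=0.
$$
As a function of $\log r$, the solution increases, and it blows up after a time that tends to $T_*$ as $\eps_1\to0$. Since $-\log(1-1/\gamma)<T_*$, we may fix $\eps_1$ so that $g$ is a smooth non-negative function of $r/q\in[1-1/\gamma,1]$.

Our distance is $\sum_vg(r_v)s_v^2/r_v$, where $r_v$ and $s_v$ take their current values. When $e=uv$ arrives, the term of $v$ changes by
\begin{equation}\label{eq.change}
2g_v\delta_vy_e+(g_v-r_vg_v')\delta_v^2+O\big((y_e^2+\delta_v^2)/q\big),
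\end{equation}
where $g_v=g(r_v)$ and we omit the subscript $e$. Substitute $y_e=\zeta_e-\delta_u-\delta_v$ and add the term of $u$. Apart from the errors in \eqref{eq.change}, the total change is at most
$$
2\zeta_e(g_u\delta_u+g_v\delta_v)-\eps_1(\delta_u^2+\delta_v^2)-(\delta_u+g_v\delta_v)^2-(g_u\delta_u+\delta_v)^2.
$$
The distance starts at $0$ and is never negative. Summing over $e$ and using Cauchy--Schwarz gives $\sum_e(\delta_{u,e}^2+\delta_{v,e}^2)\le C\|\zeta\|^2$. The first claim follows.

Now sum \eqref{eq.change} with $g$ replaced by $1$. As $\sum_e(\delta_{u,e}^2+\delta_{v,e}^2)=O(\|y\|^2)$ by Cauchy--Schwarz, and $\Phi(y)=q\sum_e\delta_{u,e}\delta_{v,e}$, we find that
$$
y^T\sC^{-1}y+\Phi(y)=\tfrac q2\|\zeta\|^2+O(\|y\|^2)\ge cq\|y\|^2.
$$
Since $\|\sC^{-1}\|=O(q)$, this gives the second claim.
\end{proof}

\section{Analysis of the linear system -- few colours}\label{S:amplify}

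For $\gamma<\gamma_*$ we need an order in which discrepancies grow. A \emph{schedule} consists of finitely many \emph{cohorts} $i$, with weights $n_i>0$ and initial levels $\alpha_i\in(0,1]$, and a finite sequence of \emph{sessions}. A session has a duration and involves two cohorts $i\ne j$. During it,
\begin{equation}\label{eq.ode}
\frac{d\alpha_i}{dt}=-\frac1{n_i},\qquad \frac{dz_i}{dt}=-\frac1{n_i}\Big(\frac{z_i}{\alpha_i}+\frac{z_j}{\alpha_j}\Big),
\end{equation}
and likewise for $j$, while the other cohorts rest. Later, a cohort will be a set of vertices with palettes of size about $\alpha_iq$, and $z_i$ will be its bias between two colours.

\begin{lemma}\label{lem.amplify}
Suppose $1<\gamma<\gamma_*$. There is a schedule with the following properties.
\begin{enumerate}
\item Its sessions form a bipartite graph on the cohorts, and all levels stay strictly above $1-1/\gamma$.
\item It has an input cohort of weight $1$ and an output cohort of weight $\rho<1$. The final level of the output equals the initial level of the input.
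\item If $z$ starts at $1$ on the input and at $0$ elsewhere, then its final value $\Gamma$ on the output satisfies $\rho\Gamma^2>1$.
\end{enumerate}
\end{lemma}

A set of $N$ vertices has a natural bias of order $N^{-1/2}$. So (3) says that an existing bias grows faster than the noise does.

\begin{proof}
The function $\beta/\sin\beta$ equals $T_*$ at $2\pi/3$. Fix $\beta\in(2\pi/3,\pi)$ with $\beta/\sin\beta<-\log(1-1/\gamma)$. For an integer $m$, put
$$
\kappa=\frac\beta{2m},\qquad h=\frac{\sin\kappa}{\sin(\beta+\kappa)},\qquad \Lambda=\frac{\sin\beta}{\sin(\beta+\kappa)}.
$$
As $m\to\infty$, we have $(2m+1)h\to\beta/\sin\beta$ and $h^{-1}\log\Lambda\to-\cos\beta>1/2$. Fix $m$ so that $e^{-(2m+1)h}>1-1/\gamma$ and $\Lambda^2>e^h$.

Let $W\ge2m$. Take cohorts $(x,+)$ and $(x,-)$ for $x=0,\dots,W$, with weight $e^{-2hx}$ and initial level $\min(1,e^{-(m-x)h})$. For each ordered pair $(x,y)\ne(W,W)$ with $|x-y|\le m$, hold a session between $(x,+)$ and $(y,-)$, of duration $(1-e^{-h})e^{-(x+y+m)h}$. Order the sessions by increasing $x+y$.

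A cohort with index $x$ enters its session with index $y$ at level $e^{-(y-x+m)h}$, and the session multiplies this level by $e^{-h}$. So (1) holds. Also (2) holds, with input $(0,+)$, either of $(W,\pm)$ as output, and $\rho=e^{-2hW}$.

In terms of $\delta_i=z_i/\alpha_i$, equation \eqref{eq.ode} reads $d\delta_i=\delta_j\,d\log\alpha_i$. Hence $\delta\ge0$ on the $+$ side, $\delta\le0$ on the $-$ side, and each $|\delta_i|$ is non-decreasing. Let $\delta(x,y)$ be the sum of $|\delta|$ over $(x,\pm)$ after all their sessions with indices less than $y$. Then
$$
\delta(x,y+1)\ge\delta(x,y)+h\,\delta(y,x).
$$
By induction on $x$, we have $\delta(x,y)>0$ whenever $y>\max(0,x-m)$.

The function $\Lambda^{x+y}\sin(\kappa(y-x+m))$ vanishes at $y=x-m$. It satisfies the same recursion with equality, because
$$
\sin\beta\,\sin(\theta+\kappa)=\sin(\beta+\kappa)\sin\theta+\sin\kappa\,\sin(\beta-\theta).
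$$
Some positive multiple of it, independent of $W$, lies below $\delta$ on the line $x+y=3m$. By induction on $x+y$ it stays below $\delta$, so $\delta(W,W)\ge c\Lambda^{2W}$. For one of the two outputs we thus have $\rho\Gamma^2\ge c(\Lambda^2e^{-h})^{2W}$, which exceeds $1$ for large $W$.
\end{proof}

\section{The process with many colours}\label{S:large}

In this section $\gamma>\gamma_*$ and all degrees are at most $q/\gamma<11q/12$. Set
$$
\eta=q^{-1/10},\qquad L=\lfloor c_1\log q\rfloor,\qquad \ell_*=\lceil q^{c_2}\rceil.
$$
Here $c_1$ is a small absolute constant, $c_2<1/100$ is small in terms of $c_1$, and $c_0=c_2/2$. We assume $\log n\le q^{c_0}$. An event is \emph{rare} if it has probability at most $\exp(-c\ell_*)$. A union of $(nq)^{O(1)}$ rare events is rare.

Let $I_v^c(t)$ be the indicator of $c\in A_v(t)$, and let $N_e$ be the number of colours available to $e$ when it arrives. Define
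$$
H_v^c(t)=\sum_{e=uv\le t}\frac{I_u^c(e-1)}{N_e},\qquad M_v^c(t)=I_v^c(t)\prod_{e=uv\le t}\Big(1-\frac{I_u^c(e-1)}{N_e}\Big)^{-1}.
$$
Call time $t$ \emph{regular} if the first $t$ edges have been coloured and, for all colours $a,b$ and all distinct vertices $u,v$,
\begin{gather}
|H_v^a(t)-H_v^b(t)|\le\eta,\label{eq.regH}\\
\Big|\sum_cM_v^c(t)-q\Big|\le\eta q,\qquad\Big|\sum_cM_u^c(t)M_v^c(t)-q\Big|\le\eta q.\label{eq.regM}
\end{gather}
Let $\tau$ be the first time that is not regular, with $\tau=\infty$ if there is none. All martingales below are stopped at $\tau$.

\begin{lemma}\label{lem.regular}
For $t<\tau$, the two sides of \eqref{eq.indep} agree to within a factor $1+O(\eta)$. For $e,t\le\tau$,
$$
N_e=(1+O(\eta))\bar N_e,\qquad M_v^c(t)=(1+O(\eta))\,I_v^c(t)\,q/r_v(t).
$$
The event that \eqref{eq.regM} fails at time $\tau$ is rare.
\end{lemma}

\begin{proof}
Suppose that $t$ is regular and that $N_e\ge q/200$ for all $e\le t$. Then $M_v^c=I_v^c\exp(H_v^c+O(1/q))$ at time $t$. By \eqref{eq.regH}, the non-zero $M_v^c$ at a vertex agree to within a factor $1+O(\eta)$. The first half of \eqref{eq.regM} gives their value, and the second half then gives \eqref{eq.indep}. In particular $N_{t+1}\ge q/200$. The next step multiplies each $M_v^c$ by $0$ or by $1+O(1/q)$, so the estimates follow by induction.

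When $e=uv$ arrives, $M_u^c$ and $M_v^c$ are both multiplied by
\begin{equation}\label{eq.xi}
\xi_c=\frac{1-\I[e\text{ gets colour }c]}{1-I_u^c(e-1)I_v^c(e-1)/N_e},
\end{equation}
which has conditional mean $1$. Each sum in \eqref{eq.regM} changes at no more than $2q$ fixed steps, by $O(1)$ each time. It is a martingale, except possibly at the single step $uv$. Theorem~\ref{thm.freedman} gives the last claim.
\end{proof}

It remains to control \eqref{eq.regH}. Fix a time $T$ and colours $a\ne b$, and apply the notation of Section~\ref{S:contract} to the graph $G_T$ of the first $T$ edges. The edges coloured $a$ or $b$ form paths and even cycles, which we call \emph{components}. Let $\sS$ have a column for each component, with entries alternately $\pm1$ on its edges and $0$ on the other edges of $G_T$.

Given the components and all other colours, we shall see that the colouring is an Ising model with energy close to $\Phi(\sS x)/2$. To apply Lemma~\ref{lem.contract}, we must show that $\sS\sS^T$ acts like $\sC$ in the directions that $\Phi$ can detect. We first describe those directions.

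Let $R=\lceil q^{1/10}\rceil$. At each vertex, split the edges into $R$ consecutive groups of size $O(q/R)$. Let $(\Theta y)_{v,i}$ be the sum of $y$ over the groups at $v$ before the $i$th. Let $\sF$ be the symmetric matrix with entry $1/(2\bar N_e)$ at $((u,i),(v,j))$ if $e=uv$ lies in group $i$ at $u$ and group $j$ at $v$, and with all other entries $0$.

Write $\sF=|\sF|^{1/2}\sO|\sF|^{1/2}$, with $\sO$ symmetric and $\|\sO\|\le1$. Put $\sW=|\sF|^{1/2}\Theta$, with columns $w_f$. Then
$$
\widetilde\Phi(y):=y^T\sW^T\sO\sW y
$$
is $\Phi(y)$ with each $s_{v,e}$ replaced by its value at the start of the group of $e$. By Cauchy--Schwarz,
\begin{equation}\label{eq.tilde}
|\widetilde\Phi(y)-\Phi(y)|=O(q/R)\|y\|^2.
\end{equation}

We have $\|\sF\|=O(1/R)$. Each diagonal entry of $|\sF|$ is at most the square root of that of $\sF^2$, and so is $O((qR)^{-1/2})$. The column of $\Theta$ for $f=uv$ has at most $R$ ones at $u$, at most $R$ ones at $v$, and zeros elsewhere. Hence, for any weights $\omega_f\ge0$,
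\begin{equation}\label{eq.w}
\|w_f\|^2\le q^{-1/3},\qquad\Big\|\sum_f\omega_fw_fw_f^T\Big\|\le C\max_v\sum_{f\ni v}\omega_f.
\end{equation}
In particular $\|\sW\|^2=O(q)$.

\begin{lemma}\label{lem.components}
Outside a rare event, if $\tau\ge T$ then every component has at most $\ell_*$ vertices, and $\|\sW(\sS\sS^T-\sC)\sW^T\|=o(1)$.
\end{lemma}

\begin{proof}
A \emph{pattern} $\pi$ is a path or cycle in $G_T$, with a proper colouring in $a,b$ and two marked edges $f_\pi,f'_\pi$, possibly equal. It has $|\pi|$ edges. It is \emph{realised} if the algorithm gives it that colouring.

For $f=uv$, let $Y_f^c(t)=M_u^c(t)M_v^c(t)/q$ if $t<f$. For $t\ge f$, let
$$
Y_f^c(t)=Y_f^c(f-1)\,N_f\,\I[f\text{ gets }c]=(1+O(\eta))\,\I[f\text{ gets }c].
$$
Let $Z_\pi(t)$ be the product of the $Y_f^c(t)$ over the edges of $\pi$, each with its colour in $\pi$. Thus $Z_\pi(0)=q^{-|\pi|}$.

Consider the factor by which a non-zero $Z_\pi$ is multiplied when $e$ arrives. By \eqref{eq.xi} there are four cases.
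\begin{itemize}
\item If $e$ misses the vertices of $\pi$, the factor is $1$.
\item If $e$ has one end on $\pi$, it is $1$, $\xi_a$, $\xi_b$ or $\xi_a\xi_b$. It has mean $1+O(q^{-2})$, and its mean distance from $1$ is $O(1/q)$.
\item If $e$ is a chord of $\pi$, its mean distance from $1$ is $O(1/q)$.
\item If $e$ is an edge of $\pi$, it is non-negative with mean $1+O(1/q)$.
\end{itemize}
It follows that $\E Z_\pi(T\wedge\tau)\le q^{-|\pi|}\exp(O(|\pi|^2/q))$. So the probability that $\tau\ge T$ and some path of $\ell_*$ edges is realised is at most $n(11/12+o(1))^{\ell_*}$. This gives the first claim.

Now fix a family $\Pi$ of patterns with at most $L+1$ edges, closed under exchanging the marks. We claim that, outside a rare event, $\tau\ge T$ implies
\begin{equation}\label{eq.pattern}
\Big\|\sum_{\pi\in\Pi}\big(\I[\pi\text{ realised}]-q^{-|\pi|}\big)w_{f_\pi}w_{f'_\pi}^T\Big\|\le q^{-1/11}.
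\end{equation}
For any numbers $\omega_\pi$, the matrix $X=\sum\omega_\pi w_{f_\pi}w_{f'_\pi}^T$ satisfies
\begin{equation}\label{eq.CS}
\|X\|\le C\max_v\sum_{\pi\ni v}|\omega_\pi|,\qquad XX^T\preceq q^{-1/3}\Big(\sum_\pi|\omega_\pi|\Big)\sum_\pi|\omega_\pi|w_{f_\pi}w_{f_\pi}^T,
\end{equation}
by Cauchy--Schwarz and \eqref{eq.w}.

Let $Z_\pi^*$ be the product, over $f\in\pi$, of
$$
200\big(1/q+\I[f\text{ gets $a$ or $b$ by time }T\wedge\tau]\big).
$$
Then $Z_\pi\le Z^*_\pi$ throughout. These factors sum to at most $600$ at each vertex. So, for small $c_1$, we always have $L^2\sum_{\pi\ni v}Z_\pi^*\le q^{1/100}$. By the four cases above, the conditional mean increments of $Z_\pi$ have total absolute value $O(L^2Z^*_\pi/q)$. The conditional means of its absolute increments have sum $O(L^2Z_\pi^*)$.

Apply \eqref{eq.w} and \eqref{eq.CS} to the symmetric process $\sum_\Pi Z_\pi(t)w_{f_\pi}w_{f'_\pi}^T$. Its total drift has norm at most $q^{-9/10}$. Its martingale part has increments and total conditional variance of norm at most $q^{-3/10}$. By Theorem~\ref{thm.freedman}, it moves by $O(\eta)$ outside a rare event. Finally $Z_\pi(T)=(1+O(L\eta))\I[\pi\text{ realised}]$, and each vertex lies in $L^{O(1)}$ realised patterns. This proves \eqref{eq.pattern}.

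Let $\mathsf P_\ell(f,f')$ count the realised paths of $\ell+1$ edges with first edge $f$ and last edge $f'$. The symmetric matrix
$$
\sS\sS^T-\sum_{\ell<L}(-1)^\ell\mathsf P_\ell
$$
has bounded entries, and at most $\ell_*$ of them are non-zero in any row. Row $f$ vanishes unless $f$ starts a realised path of $L+1$ edges, or lies on a realised cycle of at most $L+1$ edges.

Apply \eqref{eq.pattern} to these two kinds of pattern, with both marks on $f$. An edge lies on at most $(11q/12)^{j-2}$ cycles of length $j$. So the sum of $w_fw_f^T$ over the non-vanishing rows has norm $O((11/12)^L+q^{-1/11})$. For small $c_2$, this is $o(1/\ell_*)$. Hence $\sW\sS\sS^T\sW^T$ is within $o(1)$ of $\sum_{\ell<L}(-1)^\ell\sW\mathsf P_\ell\sW^T$.

By \eqref{eq.pattern} again, we may replace each $\mathsf P_\ell$ by $2q^{-\ell-1}$ times the matrix counting all such paths in $G_T$. For $\ell=0$ this matrix is $I$. For $\ell\ge1$, the matrix $\sU^T\sA^{\ell-1}\sU$ counts the corresponding walks, and those that are not paths contribute $O(\ell^2(11q/12)^{\ell-1})$ to each row. The second claim now follows from \eqref{eq.C} and $\|\sW\|^2=O(q)$.
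\end{proof}

\begin{lemma}\label{lem.H}
The event that \eqref{eq.regH} fails at time $\tau$ is rare.
\end{lemma}

\begin{proof}
It suffices to treat fixed $T,v,a,b$, with $\tau=T$. Two proper colourings of $G_T$ lie in the same \emph{class} if they differ by exchanging $a$ and $b$ on some components. The colourings in a class correspond to sign vectors $x$, where $y=\sS x$ is $1$ on edges of colour $a$ and $-1$ on edges of colour $b$. Then $I_u^a(e-1)-I_u^b(e-1)=-s_{u,e}$. For $e=uu'$ this gives
$$
N_e=N_e'+\tfrac12s_{u,e}s_{u',e},
$$
where $N'_e$ and $|s_{u,e}s_{u',e}|\in\{0,1\}$ are constant on the class.

Call a class \emph{good} if $N'_e=(1+O(\eta))\bar N_e$ for all $e\le T$ and the conclusions of Lemma~\ref{lem.components} hold. These conditions do not depend on $x$. Outside a rare event, $\tau\ge T$ implies that the class is good. So it is enough to bound the probability that \eqref{eq.regH} fails at time $T$, given a good class. Note that we do not condition on $\tau$.

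The algorithm produces each proper colouring of $G_T$ with probability $\prod_eN_e^{-1}$. Thus the law of $x$ is proportional to $\exp(x^TJx/2)$, where $J$ is the symmetric matrix of the form
$$
x^TJx=-\sum_{e=uu'}s_{u,e}s_{u',e}\log\frac{N_e'+1/2}{N_e'-1/2}.
$$
Each logarithm is $(1+O(\eta))/\bar N_e$. For real $x$, the number $|s_{u,e}|$ is at most the absolute value of $x$ on the component of $u$. Also $s_{u,e}$ changes within at most two groups at $u$. By Cauchy--Schwarz,
\begin{equation}\label{eq.J}
x^TJx=-\widetilde\Phi(\sS x)+O\big(\ell_*(\eta+R^{-1/2})\big)\|x\|^2.
\end{equation}

By Lemma~\ref{lem.contract} and \eqref{eq.tilde}, the matrix $-X^T\sO X$ has all eigenvalues at most $1-\eps+o(1)$ when $X=\sW\sC^{1/2}$. For any $X$, its non-zero eigenvalues are those of $-(XX^T)^{1/2}\sO(XX^T)^{1/2}$. Positive semidefinite matrices satisfy $\|P^{1/2}-Q^{1/2}\|\le\|P-Q\|^{1/2}$, and $\|\sW\sC\sW^T\|=O(1)$. So Lemma~\ref{lem.components} gives the same bound for $X=\sW\sS$. By \eqref{eq.J}, it also holds for $J$.

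The entries of $J$ are $O(\ell_*^2/q)$, and its absolute row sums are $O(\ell_*)$. After deleting the diagonal, we may therefore apply Lemma~\ref{lem.ising} with $\eps/2$. We have
$$
H_v^a(T)-H_v^b(T)=-\sum_{e=uv\le T}\frac{s_{u,e}}{N'_e}+O(1/q)=\langle\theta,x\rangle+O(1/q),
$$
where $\theta$ depends only on the class and $\|\theta\|^2=O(\ell_*/q)$. The conditional probability that this exceeds $\eta$ in absolute value is at most $2\exp(-c\eta^2q/\ell_*)$.
\end{proof}

By Lemma~\ref{lem.regular}, if $\tau$ is finite then edge $\tau$ is coloured, so \eqref{eq.regH} or \eqref{eq.regM} fails at time $\tau$. Both events are rare. This proves parts~(1) and~(2) of Theorem~\ref{thm.main}.

\section{The process with few colours}\label{S:small}

Now let $1<\gamma<\gamma_*$. If $q<\Delta$ a star suffices, so we may assume that $q$ is large. We construct a random ordered bipartite graph with degrees at most $q/\gamma$, independently of the algorithm's choices, on which the algorithm fails with probability $1-o(1)$. Some outcome of the construction then proves part~(3).

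We let the process continue after a failure: each end of the offending edge discards a uniformly random colour from its palette. An edge to a vertex with palette $B$ then always acts by the kernel $K_B$.

Let $N_0=\lceil\exp(C_0\log^2q)\rceil$, where $C_0$ is a large constant. We run copies $k=0,1,\dots$ of the schedule of Lemma~\ref{lem.amplify} in turn, the output of each being the input of the next. Up to rounding, $N_k=\rho^kN_0$, and cohort $i$ of copy $k$ has $N^{(i)}=n_iN_k$ vertices. Each vertex of a new cohort first receives $\lfloor(1-\alpha_i)q\rfloor$ pendant edges. This gives the cohort independent uniformly random palettes of the right size.

A session of duration $t$ consists of $\lfloor tqN_k\rfloor$ \emph{steps}. At each step we choose a uniformly random vertex from each of the two cohorts and join them. We skip the step if they are already adjacent, or if either has degree at least $q/\gamma-2$.

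We use at most $\log N_0/(2\log|\Gamma|)$ copies. Since $\rho\Gamma^2>1$, we always have $N_k\ge N_0^c$, with $c>0$ independent of $C_0$. The expected number of repeated pairs is $O(q^2\log^2q)$. By Chernoff's inequality and Lemma~\ref{lem.amplify}(1), the degree limit is reached with probability $o(1)$. So with probability $1-o(1)$, at most $q^3$ steps are skipped.

Let $\mu_i$ be the empirical law of the palettes in cohort $i$. Ignoring skips, a step with cohort $j$ takes $\mu_i$, in conditional mean, to $\mu_iQ$, where
$$
Q=I+\frac1{N^{(i)}}\Big(\int K_B\,\mu_j(dB)-I\Big).
$$
Let $\nu_i$ start as the uniform law on sets of the initial size, and evolve by these same kernels $Q$. For every outcome of the process, $\nu_i$ is a sequential law. Its distribution of sizes is deterministic, with mean $\alpha_iq+O(1)$. Put $\zeta_i=\mu_i-\nu_i$.

Call a function $F(A,B)$ \emph{simple} if $|F|\le1$ and, for some three colours, $F$ depends only on $|A|$, $|B|$, $|A\cap B|$ and on which of those colours lie in $A$ and in $B$.

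\begin{lemma}\label{lem.noise}
With probability $1-o(1)$, at most $q^3$ steps are skipped, and throughout each copy $k$,
$$
|\zeta_i(F(\cdot,B))|\le q^7N_k^{-1/2},\qquad|(\zeta_i\otimes\zeta_j)(F)|\le q^{10}N_k^{-1},
$$
for all its cohorts $i\ne j$, all simple $F$ and all $B$.
\end{lemma}

\begin{proof}
Write $N=N_k$. Let $d_t$ be the change that step $t$ would make to $\mu_i$ if it were not skipped, minus its conditional mean. Regard the independent centred terms of the initial $\zeta_i$ as further such differences. A cohort has $O(qN)$ of them, each of $\ell_1$-norm $O(1/N)$. Let $S_{i,t}$ be their partial sums.

Skipped steps alter $\zeta_i$ by $O(q^3/N)$ in $\ell_1$-norm, and we may disregard them. Then $\zeta_{i,t}=\zeta_{i,t-1}Q_t+d_t$, so
$$
\zeta_{i,t}=S_{i,t}+\sum_{s\le t}S_{i,s-1}(Q_s-I)Q_{s+1}\cdots Q_t.
$$
Thus $\zeta_{i,t}$ is a linear combination of measures $S_{i,s}K_{B_1}\cdots K_{B_l}$, with total absolute coefficient $O(q)$.

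Every simple function is a combination, with coefficients in $[-1,1]$, of $O(q^3)$ indicator functions from a fixed list of size $q^{O(1)}$. Let $\mathcal G$ consist of all functions obtained from this list by applying kernels $K_B$ in either argument. Any $q$ kernels empty a set, so $|\mathcal G|\le\exp(O(q^2))$.

By Theorem~\ref{thm.freedman}, with probability $1-\exp(-cq^3)$, the integral against $S_{i,t}$ of any $F\in\mathcal G$ in one argument, the other being fixed, is always at most $q^2N^{-1/2}$ in absolute value. Stop when this first fails.

For fixed $s,s'$ and $F\in\mathcal G$, consider $(S_{i,s\wedge t}\otimes S_{j,s'\wedge t})(F)$. Products of simultaneous differences contribute $O(q/N)$ in total. The rest is a martingale with $O(qN)$ increments of size $O(q^2N^{-3/2})$. With probability $1-\exp(-cq^3)$, all these processes are therefore $O(q^4/N)$. Multiplying by the coefficients above gives both bounds.
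\end{proof}

We work on the event of Lemma~\ref{lem.noise}. From now on, put $e_k=q^9N_k^{-1/2}$ and $\eps=q^{-1/20}$. Replacing $\mu_j$ by $\nu_j$ changes each row of $\int K_B\,\mu_j(dB)$ by at most $e_k/q$ in $\ell_1$-norm. Negligible quantities are smaller still.

Fix colours $a\ne b$, and let a star denote the result of exchanging them. Put
$$
\sigma(A)=\I[a\in A]-\I[b\in A],\qquad z_i=\nu_i(\sigma),\qquad D_i=\|\nu_i-\nu_i^*\|_1\ge|z_i|.
$$
Write $z(k)$ and $D(k)$ for the initial values at the input of copy $k$. Thus $z(0)=D(0)=0$. The next lemma shows that the equations for $z$ factorise, with an error that is small relative to the bias itself.

\begin{lemma}\label{lem.recursion}
As long as $|z(k)|\le q^{-1/16}$ for all pairs of colours, we have, for each pair,
$$
z(k+1)=(\Gamma+O(\eps))\,z(k)+O(e_k),
$$
and $D_i=O(|z(k)|+e_k)$ throughout copy $k$.
\end{lemma}

\begin{proof}
Suppose that so far $|z_i|\le\eps$ for all cohorts and all pairs. Then $\nu_i(c\in A)=\alpha_i+O(\eps)$ for every colour $c$. We claim that a step between $i$ and $j$ changes $z_i$ by
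\begin{equation}\label{eq.zstep}
-\frac1{qN^{(i)}}\Big(\frac{z_i}{\alpha_i}+\frac{z_j}{\alpha_j}+O\big(\eps(D_i+D_j)+e_k\big)\Big),
\end{equation}
and that
\begin{equation}\label{eq.Dstep}
D_i\le D_i^{\rm start}+C\max\big(|z_j|+\eps D_j+e_k\big).
\end{equation}
Here $D_i^{\rm start}$ is the value at the start of the copy, and the maximum is over all cohorts and all earlier times in the copy.

Let $\bar N=q\alpha_i\alpha_j$, and let $p_c(A,B)$ be the probability that $K_B$ deletes $c$ from $A$. By Lemma~\ref{lem.coupling}, $|A\cap B|=(1+O(\eps))\bar N$ outside a set of negligible $\nu_i\otimes\nu_j$-measure. The same holds with either law starred. For such $A,B$,
$$
p_a(A,B)-p_b(A,B)=\frac{\I[a\in A\cap B]-\I[b\in A\cap B]}{\bar N}+O(\eps/q).
$$
The error term changes sign when both sets are starred. Its integral is therefore half its integral against $\nu_i\otimes\nu_j-\nu_i^*\otimes\nu_j^*$, which is $O(\eps(D_i+D_j)/q)$. The integral of the main term factorises, and we get \eqref{eq.zstep}.

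Next let $m=\nu_j-\nu_j^*$. A step increases $N^{(i)}D_i$ by at most $O(e_k/q)$ plus
\begin{equation}\label{eq.m}
\frac12\int\nu_i(dA)\sum_c\Big|\int\big(p_c(A,B)-p_c(A,B^*)\big)\,m(dB)\Big|.
\end{equation}
For $A,B$ as above, the inner integrand is
$$
\begin{cases}
\pm\I[c\in A]\sigma(B)/\bar N+O(\eps/q)&\text{if }c\in\{a,b\},\\
-\I[c\in A\cap B]\sigma(A)\sigma(B)/\bar N^2+O(\eps/q^2)&\text{otherwise.}
\end{cases}
$$
We have $m(\sigma)=2z_j$. For any choice of signs, Lemma~\ref{lem.coupling} shows that $\sum_c\pm\I[c\in B]$ is within $O(q^{3/5})$ of a constant, outside a set of negligible $|m|$-measure. Hence, up to a negligible term,
$$
\sum_c\Big|\int\I[c\in B]\sigma(B)\,m(dB)\Big|\le2q|z_j|+O(q^{3/5})D_j.
$$
So \eqref{eq.m} is $O((|z_j|+\eps D_j+e_k)/q)$. Summing over the $O(qN^{(i)})$ steps gives \eqref{eq.Dstep}.

By \eqref{eq.Dstep}, $\max D_i\le C(D(k)+\max|z_i|+e_k)$. All cohorts but the input start with $z_i=D_i=0$. Comparing \eqref{eq.zstep} with \eqref{eq.ode} by Gronwall's inequality, we obtain
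\begin{gather*}
z(k+1)=\Gamma z(k)+O(\eps D(k)+e_k),\\
\max|z_i|+D(k+1)\le C(|z(k)|+\eps D(k)+e_k).
\end{gather*}
Since $|\Gamma|>1$ and $e_k$ increases, these give $D(k)\le C'(|z(k)|+e_k)$ by induction on $k$, for a constant $C'$. In particular $\max|z_i|=O(q^{-1/16})$, so our initial supposition persists from step to step. The lemma follows.
\end{proof}

We next show that the noise does create a bias. The bound $e_k$ is too crude for this, so we linearise exactly over the first few copies.

\begin{lemma}\label{lem.seed}
There is a deterministic $k_2\le\log N_0/(2\log|\Gamma|)$ such that, with probability $1-o(1)$, we have $|z(k_2)|\le q^{-1/16}$ for all pairs of colours, and $|z(k_2)|>q^{-1/14}$ for all but $o(q^2)$ pairs.
\end{lemma}

\begin{proof}
Let $k_1=O(\log q)$ be least with $(|\Gamma|\sqrt\rho)^{k_1}\ge q^{10}$, and consider the copies before $k_1$. Let $u_i$ be the average of $\nu_i$ over all permutations of the colours. It is deterministic.

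Every permutation is a product of at most $q$ transpositions, so Lemma~\ref{lem.recursion} gives $\|\nu_i-u_i\|_1\le q^{O(1)}N_0^{-1/2}$. With Lemma~\ref{lem.noise}, we get, for simple $F$,
\begin{equation}\label{eq.bilinear}
\begin{split}
|(\mu_i\otimes\mu_j-u_i\otimes u_j)(F)|&\le q^{O(1)}N_0^{-1/2},\\
|((\mu_i-u_i)\otimes(\mu_j-u_j))(F)|&\le q^{O(1)}N_0^{-1}.
\end{split}
\end{equation}

For $1\le l\le q$, put $Z_{i,l}=\mu_i(\sigma\,\I[|A|=l])$ and $u_i(l)=u_i(|A|=l)$. The degree limit gives $Z_{i,l}=0$ for $l<l_0:=(1-1/\gamma)q$.

If $B$ has law $u_j$, the colour deleted from $A$ is uniform on $A$. If $A$ has law $u_i$ and $|B|\ge l_0$, it is uniform on $B$ and independent of $|A|$, up to a negligible error. So, by \eqref{eq.bilinear}, the conditional mean change of $Z_{i,l}$ in a step is
\begin{equation}\label{eq.linear}
\frac1{N^{(i)}}\Big(\frac l{l+1}Z_{i,l+1}-Z_{i,l}-u_i(l+1)\,\omega_j\Big),\qquad\omega_j=\sum_{l}\frac{Z_{j,l}}{\max(l,l_0)},
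\end{equation}
up to an error $q^{O(1)}N_0^{-2}$, where again we ignore skips.

The linear system \eqref{eq.linear} has deterministic coefficients, and it expands $\ell_1$-norms by a bounded factor in each copy. Hence, at the input of copy $k_1$,
$$
\mu_i(\sigma)=\Xi+O(q^{O(1)}/N_0).
$$
Here $\Xi$ is a martingale, the sum of the differences $d_t$ applied to deterministic functions $\phi_t(|A|)\sigma(A)$ with $|\phi_t|\le q^{O(1)}$. The error includes the skipped steps.

The coefficient $\phi_t$ for the initial palettes of the input of copy $0$ is $(1+o(1))\Gamma^{k_1}$. To see this, run \eqref{eq.linear} from a unit value there, and now let
$$
z_i=\sum_lZ_{i,l},\qquad D_i=\max_l|Z_{i,l}|/u_i(l).
$$
Sizes under $u_i$ are concentrated, so \eqref{eq.zstep} holds with $e_k=0$. By induction on the steps,
$$
|Z_{i,l}|\le u_i(l)\big(D_i^{\rm start}+(q-l)\max|\omega_j|\big),
$$
so \eqref{eq.Dstep} also holds with $e_k=0$. As in Lemma~\ref{lem.recursion}, each copy then multiplies $z$ by $\Gamma+O(\eps)$.

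By \eqref{eq.bilinear}, the conditional variances of the increments of $\Xi$ sum to $s^2+O(q^{O(1)}N_0^{-3/2})$, where $s$ is deterministic and does not depend on $a,b$. Counting only the initial palettes for the lower bound, we have
$$
c|\Gamma|^{k_1}N_0^{-1/2}\le s\le q^{O(1)}N_0^{-1/2}.
$$
In particular $e_{k_1}=O(s/q)$, and $z(k_1)=\Xi+O(s/q)$.

The increments of $\Xi$ are at most $q^{O(1)}/N_0$, so $\Xi/s$ is asymptotically standard normal. By Markov's inequality and Theorem~\ref{thm.freedman}, with probability $1-o(1)$, we have $|z(k_1)|\ge s/\log q$ for all but $o(q^2)$ pairs, and $|z(k_1)|\le s\log q$ for all pairs.

Let $k_2$ be the largest $k$ with $|\Gamma|^{k-k_1}s\le q^{-1/15}$. It satisfies the stated bound, so $\eps k_2=o(1)$. Since $e_k$ grows by the factor $\rho^{-1/2}<|\Gamma|$, Lemma~\ref{lem.recursion} gives, by induction,
$$
z(k)=\Gamma^{k-k_1}\big((1+o(1))z(k_1)+O(s/q)\big)\qquad(k_1\le k\le k_2).
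$$
This completes the proof.
\end{proof}

Finally, we turn this bias into a failure. Stop before copy $k_2$, and let $\mu,\nu$ be the two laws of its input cohort. Put $d=\lfloor0.9q\rfloor$ and $d'=\lfloor0.91q\rfloor$, and note that $d'+1\le q/\gamma$.

A vertex of \emph{height} $0$ is a uniformly random member of that cohort. A vertex of height $k+1$ is a new vertex joined in turn to $d$ separately constructed vertices of height $k$. For each $k\le\log q$, we also construct $d'$ \emph{probes}, each joined to $d'$ vertices of height $k$ of its own. We then join these probes to a new \emph{root}.

These trees have $\exp(O(\log^2q))$ leaves in all, with a constant independent of $C_0$. So for large $C_0$ the leaves are distinct with probability $1-o(1)$; otherwise we omit the trees. Replacing $\mu$ by $\nu$ at a leaf changes the law of its parent's next palette by at most $e_{k_2}$. At a total cost $o(1)$ in probability, we may thus take the leaves to have independent palettes of law $\nu$. The palettes at each height are then independent and sequential.

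Let $x_k^c$ be the probability that $c$ is free at a vertex of height $k$, before it is joined to its parent. Let $A_t$ be the palette of a new vertex after $t$ edges to such vertices. Put
$$
W_t=2q^{3/5}+\sum_cx_k^c\,\P(c\in A_t),
$$
which is non-increasing in $t$. By Lemma~\ref{lem.coupling}, the number of colours available to the next edge lies in $[W_t-4q^{3/5},W_t]$, except with negligible probability. So, up to negligible terms,
\begin{equation}\label{eq.tree}
1-\frac{x_k^c}{W_t-4q^{3/5}}\ \le\ \frac{\P(c\in A_{t+1})}{\P(c\in A_t)}\ \le\ 1-\frac{x_k^c}{W_t}.
\end{equation}
Here the negligible terms are added to $\P(c\in A_{t+1})$, and the lower bound requires $W_t>4q^{3/5}$. Call $k$ \emph{terminal} if $\sum_{t<d'}1/W_t\ge\log^2q$. Height $0$ is not terminal, since all the $x_0^c$ are bounded away from zero.

Suppose that some $k\le\log q$ is terminal. As $\sum_cx_k^c\ge q/10$, at least $0.095q$ colours have $x_k^c\ge1/200$. By \eqref{eq.tree}, with probability $1-o(1)$, none of them is free at any of the probes. The root then has at most $0.905q$ colours for its $d'$ edges, and the algorithm fails.

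It remains to show that such a $k$ exists. If $k$ is not terminal, then $W_t\ge q/(101\log^2q)$ for all $t\le d$. So \eqref{eq.tree} gives
\begin{equation}\label{eq.map}
\log x_{k+1}^c=-\theta x_k^c+O(q^{-1/3}),\qquad\theta=\sum_{t<d}1/W_t\le\log^2q.
\end{equation}
Let $x_k^-$ and $x_k^+$ be the $\lceil q/3\rceil$th smallest and largest of the $x_k^c$, and let $\lambda_k=\log(x_k^+/x_k^-)$. By Lemma~\ref{lem.seed}, $\lambda_0\ge x_0^+-x_0^-\ge q^{-1/14}$.

Since $\sum_cx_{k+1}^c=q-d$, we have $x_{k+1}^+\le0.31$. By \eqref{eq.map}, $\theta x_k^-\ge1.15$. Therefore, as long as no height is terminal,
$$
\lambda_{k+1}=\theta x_k^-(e^{\lambda_k}-1)+O(q^{-1/3})\ge1.1\lambda_k.
$$
But \eqref{eq.map} also gives $\lambda_{k+1}\le\log^2q+1$. Since $\log1.1>1/14$, some $k\le\log q$ must be terminal.

The whole graph is bipartite and has $\exp(O(\log^2q))$ vertices. This proves Theorem~\ref{thm.main}(3).

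\begin{thebibliography}{99}

\bibitem{BMN} A. Bar-Noy, R. Motwani and J. Naor (1992). The greedy algorithm is optimal for on-line edge coloring. \emph{Inform. Process. Lett.} \textbf{44}, 251--253.

\bibitem{BB} R. Bauerschmidt and T. Bodineau (2019). A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} \textbf{276}, 2582--2588.

\bibitem{BSVW1} J. Blikstad, O. Svensson, R. Vintan and D. Wajc (2024). Online edge coloring is (nearly) as easy as offline. \emph{Proc. STOC 2024}.

\bibitem{BSVW2} J. Blikstad, O. Svensson, R. Vintan and D. Wajc (2025). Online edge coloring: sharp thresholds. \emph{Proc. FOCS 2025}.

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta (2006). Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} \textbf{232}, 222--258.

\bibitem{BL} G. Brightwell and M. J. Luczak (2013). A fixed-point approximation for a routing model in equilibrium. arXiv:1306.5002.

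\bibitem{DGS} A. Dudeja, R. Goswami and M. Saks (2025). Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs. \emph{Proc. SODA 2025}.

\bibitem{EKZ} R. Eldan, F. Koehler and O. Zeitouni (2022). A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields} \textbf{182}, 1035--1051.

\bibitem{HH} P. Hall and C. C. Heyde (1980). \emph{Martingale Limit Theory and its Application}. Academic Press.

\bibitem{KLSST} J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney and J. Tarnawski (2022). Online edge coloring via tree recurrences and correlation decay. \emph{Proc. STOC 2022}.

\bibitem{L} M. J. Luczak (2012). A quantitative differential equation approximation for a routing model. arXiv:1212.3231.

\bibitem{T} J. A. Tropp (2011). Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.} \textbf{16}, 262--270.

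\end{thebibliography}

\end{document}
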